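\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\YY}{\mathbb Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\tow}{\rightharpoonup}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Implicitly constituted fluids below the compactness threshold]{On unsteady flows of implicitly constituted incompressible fluids at and below the compactness threshold}
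\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider unsteady internal flows of incompressible fluids in which the stress and the wall traction are tied to the velocity by implicit monotone relations, with growth exponent $r$ in the bulk. Weak solutions satisfying the energy inequality are known to exist for all data when $r>2d/(d+2)$, the range in which $W^{1,r}$ is compactly embedded in $L^2$. We treat the remaining exponents, in any bounded Lipschitz domain and for every initial velocity and force. For $1<r<2d/(d+2)$ we construct a weak solution that satisfies the energy inequality at all times and the energy identity at almost all times. For $r=2d/(d+2)$ we construct a weak solution in the energy class that satisfies the energy inequality up to an arbitrarily small prescribed error. The proof converts a loss of compactness in the approximations into a strict gain of energy, which is then spent on convex integration.
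\end{abstract}

\maketitle

\section{Formulation of the problem and of the main result}\label{S1}

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain with outer normal $n$, let $T>0$, and put $Q=(0,T)\times\Omega$ and $\Gamma=(0,T)\times\partial\Omega$. With the density normalized to one, an internal flow of a homogeneous incompressible fluid is described by
\begin{equation}\label{P}
\begin{aligned}
\diver v=0,\qquad \pt v+\diver(v\otimes v)&=-\nabla p+\diver S+b &&\text{in }Q,\\
G(S,Dv)&=0&&\text{in }Q,\\
v\cdot n=0,\qquad g(s,v_\tau)&=0&&\text{on }\Gamma,\\
v(0,\cdot)&=v_0&&\text{in }\Omega.
\end{aligned}
\end{equation}
Here $Dv$ is the symmetric gradient, $S$ is the symmetric extra stress, the subscript $\tau$ marks tangential parts, and $s=-(Sn)_\tau$. For smooth solutions the quantity
\begin{equation}\label{E}
E(t):=\frac12\|v(t)\|_2^2+\int_0^t\Big(\int_\Omega S:Dv+\int_{\partial\Omega}s\cdot v-\langle b,v\rangle\Big)
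\end{equation}
is equal to $E_0:=\frac12\|v_0\|_2^2$. The \emph{energy inequality} is the requirement $E(t)\le E_0$.

The constitutive functions enter only through their null sets $\cA=\{G=0\}\subset\R^{d\times d}_{\rm sym}\times\R^{d\times d}_{\rm sym}$ and $\cB=\{g=0\}\subset\R^d\times\R^d$. For some $r\in(1,\infty)$, with $r'=r/(r-1)$, we assume:
\begin{itemize}
\item[(A1)] $(0,0)\in\cA$, and $(S_1-S_2):(D_1-D_2)\ge0$ for all $(S_1,D_1),(S_2,D_2)\in\cA$;
\item[(A2)] if $(S-\hat S):(D-\hat D)\ge0$ for all $(\hat S,\hat D)\in\cA$, then $(S,D)\in\cA$;
\item[(A3)] $S:D\ge c(|S|^{r'}+|D|^r)-C$ on $\cA$, for some $c,C>0$.
\end{itemize}
The same is assumed of $\cB$, with an exponent $q\in(1,\infty)$ in place of $r$. These properties follow from the conditions (G1)--(G4) and (g1)--(g4) of \cite{BMM23}; see \cite[Lemma 3.2]{BMM21}.

Bul\'i\v cek, M\'alek and Maringov\'a \cite[Theorem 5.1]{BMM23} proved that \eqref{P} has, for arbitrary data, a weak solution satisfying the energy inequality, provided that
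\[
r>r_*:=\frac{2d}{d+2}.
\]
For $r\le r_*$ the energy bounds no longer prevent $v\otimes v$ from concentrating. This raises the question:
\begin{quote}
\emph{Is $r_*$ a threshold for the existence of weak solutions, or only for the compactness method?}
\end{quote}
We show that the second alternative holds. The precise statement is Theorem~\ref{main}; informally it reads as follows.
\begin{center}
\fbox{\begin{minipage}{.86\linewidth}
\emph{For all data and all $r,q>1$, problem \eqref{P} has a weak solution in the energy class that attains $v_0$ strongly. If $r\ne r_*$, it satisfies the energy inequality. If $r=r_*$, it does so up to an error that can be prescribed arbitrarily small.}
\end{minipage}}
\end{center}

\medskip
\textbf{Overview of earlier results.} For explicit power laws the range $r>r_*$ was reached by Diening, R\r u\v zi\v cka and Wolf \cite{DRW} through a parabolic Lipschitz truncation; see also \cite{BDS}. Implicit relations were included in \cite{BGMS} and \cite{BMM23}.

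For $r\le r_*$, Abbatiello and Feireisl \cite{AF} obtained dissipative solutions. Their momentum equation contains an additional Reynolds stress, and the constitutive equation need not hold. Burczak, Modena and Sz\'ekelyhidi \cite{BMS} studied power laws on the torus by convex integration. For $r<r_*$ they found non-unique solutions satisfying the energy inequality, but from initial data produced by the construction. For an arbitrary datum they found distributional solutions with gradient in $L^p$, $p<r_*$. Those solutions satisfy no energy inequality and attain the datum only weakly in $L^2$.

The closest work in spirit is that of Demmel and Wiedemann \cite{DW}. Improving on \cite{SW}, they constructed energy-admissible solutions of the Euler equations on the torus for every $L^2$ datum. They restart a subsolution at a time when it has an energy deficit, form a convex combination with the original one, mollify, and apply convex integration. We share their principle that the deficit itself pays for the construction. However, neither convex combinations nor mollification preserve the relation $G(S,Dv)=0$, and domains with boundary are left open in \cite{DW} even for the Euler equations.

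\textbf{Method.} We mix an approximate solution with a second field, which is chosen so that the \emph{mixture} obeys the constitutive equations exactly. Monotonicity gives the resulting extra term in the energy balance a favourable sign. Letting the mixing weight grow in time then produces a dichotomy: either the approximations converge strongly, or the energy inequality becomes strict. In the second case we remove the Reynolds stress by convex integration.

Several ingredients are borrowed. The generalized energy and the plane waves come from \cite{DLS}, and temporal correctors from \cite{BV,CL}. The use of a single moving vortex that cancels the stress on time average is due to Bru\`e, Colombo and Kumar \cite{BCK}; see \cite{NW} for three dimensions. The identification of the stress combines the intrinsic scaling of \cite{DRW,BDS} with truncation and projection in the manner of \cite{FM}; compare \cite{SX}.

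\textbf{Structure of the paper.} Sect.~\ref{S2} lists examples and Sect.~\ref{S3} states the theorem. Sect.~\ref{S4} introduces subsolutions and Sect.~\ref{S5} the perturbations. The proof is completed in Sect.~\ref{S6}, and Sect.~\ref{S7} discusses extensions and what remains open.

\section{Examples of constitutive equations}\label{S2}

In three dimensions the new range is $1<r\le\frac65$, which corresponds to strong shear thinning. For these $r$, conditions (A1)--(A3) hold for the power-law, Carreau and Herschel--Bulkley models
\[
S=|D|^{r-2}D,\qquad S=(1+|D|^2)^{\frac{r-2}2}D,\qquad D=\big((|S|-\tau_*)^+\big)^{r'-1}\frac S{|S|}.
\]
They also hold for Glen's law $D=|S|^{k-1}S$, where the new range is $k\ge5$. On the boundary one may take Navier's slip, power-law slip or stick-slip. Neither $\cA$ nor $\cB$ has to be single-valued, strictly monotone or derived from a potential.

\section{Notation, function spaces and precise formulation of the main result}\label{S3}

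We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $(\cdot,\cdot)$ for the integral of a scalar product over $\Omega$. The space $H$ is the closure in $L^2(\Omega;\R^d)$ of the smooth, compactly supported solenoidal fields. For $1<p\le\infty$,
\[
V_p:=\{\varphi\in W^{1,p}(\Omega;\R^d)\cap L^2(\Omega;\R^d):\ \diver\varphi=0,\ \varphi\cdot n=0\text{ on }\partial\Omega\}.
\]
Since $r_*=1$ for $d=2$, only $d\ge3$ has to be considered.

\begin{theorem}\label{main}
Let $d\ge3$, $1<r\le r_*$ and $1<q<\infty$, and let $\cA$ and $\cB$ satisfy {\rm(A1)--(A3)}. Let $v_0\in H$ and $b\in L^{r'}(0,T;V_r^*)$. Let $\omega:(0,T]\to(0,1]$ be nondecreasing with $\omega(0_+)=0$. Then there exist
\[
v\in L^r(0,T;V_r)\cap C_w([0,T];H)\ \text{ with trace in }L^q(\Gamma),\qquad S\in L^{r'}(Q),\qquad s\in L^{q'}(\Gamma)
\]
such that, for all $t\in[0,T]$ and $\varphi\in V_\infty$,
\begin{equation}\label{WF}
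(v(t)-v_0,\varphi)+\int_0^t\Big((S-v\otimes v,D\varphi)+\int_{\partial\Omega}s\cdot\varphi\Big)=\int_0^t\langle b,\varphi\rangle .
\end{equation}
The equations $G(S,Dv)=0$ and $g(s,v_\tau)=0$ hold a.e.\ in $Q$ and on $\Gamma$, respectively, and $\|v(t)-v_0\|_2\to0$ as $t\to0_+$. Moreover:
\begin{itemize}
\item[(i)] if $r<r_*$, then $E(t)\le E_0$ for all $t$, and $E(t)=E_0$ for a.a.\ $t$;
\item[(ii)] if $r=r_*$, then $E(t)\le E_0+\omega(t)$ for all $t\in(0,T]$.
\end{itemize}
\end{theorem}

In case (i) the energy inequality therefore also holds from almost every initial time. Lipschitz test functions are the natural ones, since the energy bounds control $v\otimes v$ only in $L^\infty(0,T;L^1(\Omega))$.

From now on the hypotheses of the theorem are in force; in particular $r<2$. We treat the bulk and the boundary together. Put $\YY=L^r(Q)\times L^q(\Gamma)$ and $L\varphi=(D\varphi,\varphi|_{\partial\Omega})$. For $\sigma=(S,s)\in\YY^*$ and $\xi=(\xi_1,\xi_2)\in\YY$ let
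\[
[\sigma,\xi]=\int_\Omega S:\xi_1+\int_{\partial\Omega}s\cdot\xi_2,
\]
a function of time. We write $\sigma\in\cM\xi$ if $(S,\xi_1)\in\cA$ and $(s,\xi_2)\in\cB$ almost everywhere. By (A3), $|S|\le C(1+|D|^{r-1})$ on $\cA$. Hence $\cA$, being maximal monotone and locally bounded, contains a point over every $D$. The point with least $|S|$ is a Borel function of $D$, which we call the minimal selection. The same applies to $\cB$.

Let $\VV$ be the closure of $C^1([0,T])\otimes V_\infty$ in the norm $\|\varphi\|_{L^2(Q)}+\|L\varphi\|_\YY$. It is reflexive. Korn's inequality gives $\VV\subset L^r(0,T;V_r)$, so $b\in\VV^*$. As usual, mollification in time shows that a function $\zeta\in\VV$ with $\pt\zeta\in\VV^*$ lies in $C([0,T];H)$ and may be used to test its own equation.

Evolution equations are understood by testing with $V_\infty$. Thus $L^*\sigma$ is the functional $\varphi\mapsto[\sigma,L\varphi]$, and for symmetric $F$ the symbol $\diver F$ means $\varphi\mapsto-(F,D\varphi)$. Fluxes $F$ that differ by a scalar function times the identity are identified, and $\|F\|_1$ refers to the trace-free part.

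For $\alpha>0$ and $z\in H$, define $P_\alpha z\in V_2$ by $(P_\alpha z,\varphi)+\alpha(DP_\alpha z,D\varphi)=(z,\varphi)$ for all $\varphi\in V_2$. The operator $P_\alpha$ is compact and self-adjoint on $H$, satisfies $0\le P_\alpha\le I$, and tends strongly to $I$ as $\alpha\to0$. Also
\begin{equation}\label{Pa}
z=P_\alpha z-\diver(\alpha DP_\alpha z),\qquad\|\alpha DP_\alpha z\|_2\le\sqrt\alpha\,\|z\|_2 .
\end{equation}

\section{Subsolutions and their properties}\label{S4}

\begin{definition}\label{sub}
A \emph{subsolution} is a triple $\bu=(u,\sigma,F)$ such that
\begin{itemize}
\item[(a)] $u\in\VV\cap C_w([0,T];H)$, $u(0)=v_0$, $\sigma\in\YY^*$, and $F:[0,T]\to L^1(\Omega;\R^{d\times d}_{\rm sym})$ is bounded;
\item[(b)] the map $t\mapsto(u(t),F(t))\in L^2(\Omega)\times L^1(\Omega)$ is continuous at a.a.\ $t$;
\item[(c)] $\pt u+L^*\sigma+\diver F=b$ and $\sigma\in\cM Lu$.
\end{itemize}
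\end{definition}

For a symmetric field $R$ let $|R|_*=\int_\Omega(\tr R-d\,\lambda_{\min}(R))$. This functional is sublinear and comparable to $\|R\|_1$, and $|R|_*\le\int_\Omega\tr R$ if $R\ge0$. With a triple satisfying (a) we associate the functions of time
\[
m=|F-u\otimes u|_*,\qquad W=\int_0^t\big([\sigma,Lu]-\langle b,u\rangle\big),\qquad E=\tfrac12\|u\|_2^2+W,\qquad\cE=E+\tfrac12m.
\]
They inherit the indices of the triple. If $m=0$ a.e., then (c) is \eqref{WF} together with the constitutive equations. Note that
\begin{equation}\label{convex}
\|u\|_2^2+m=\int_\Omega\big(\tr F+d\,\lambda_{\max}(u\otimes u-F)\big)\quad\text{is convex in }(u,F).
\end{equation}

By (A3) and Young's inequality, every subsolution with $\cE\le E_0+1$ satisfies
\begin{equation}\label{apriori}
\sup_t\big(\|u\|_2+m+\|F\|_1\big)+\|u\|_\VV+\|\sigma\|_{\YY^*}\le C_0,
\end{equation}
where $C_0$ depends only on the data. By (c), such subsolutions are equicontinuous in the weak topology of $H$. Any sequence of them thus has a subsequence for which
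\begin{equation}\label{conv}
u_j\tow u\text{ in }\VV,\qquad\sigma_j\tow\sigma\text{ in }\YY^*,\qquad u_j(t)\tow u(t)\text{ in }H\text{ for every }t,
\end{equation}
with $u\in C_w([0,T];H)$.

\subsection{Approximate solutions}
We cut off the convective term as in \cite{BMM23}, but adapt the level of the cut-off to the solution. This makes the error small uniformly in time.

\begin{lemma}\label{approx}
Let $a\in[0,T)$, $\zeta_a\in H$, $\psi\in\VV$, $h\in\VV^*$, $\kappa\in C([a,T];[0,4])$ and $\e>0$. On $[a,T]$ there exist $\zeta\in\VV\cap C_w([a,T];H)$, $\sigma\in\cM L(\zeta+\psi)$ and $\Phi$ such that
\[
\pt\zeta+L^*\sigma+\diver\Phi=h,\qquad\zeta(a)=\zeta_a,\qquad\sup_t\|\Phi-\kappa\,\zeta\otimes\zeta\|_1\le\e .
\]
The pair $(\zeta,\Phi)$ is continuous into $L^2\times L^1$ off a countable set, and
\begin{equation}\label{mono}
t\mapsto\tfrac12\|\zeta(t)\|_2^2+\int_a^t\big([\sigma,L\zeta]-\langle h,\zeta\rangle\big)
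\end{equation}
is nonincreasing. If $\kappa=0$, then $\Phi=0$, $\zeta\in C([a,T];H)$, and \eqref{mono} is constant.
\end{lemma}

\begin{proof}
Fix a Lipschitz function $\phi$ with $1_{[0,1]}\le\phi\le1_{[0,2]}$, and put $\Phi_k(\zeta)=\kappa\,\phi(|\zeta|^2/k)\,\zeta\otimes\zeta$. This flux is bounded. It satisfies $(\Phi_k(\zeta),D\zeta)=0$, because the integrand is $\zeta\cdot\nabla$ of a function of $|\zeta|^2$.

For fixed $k$, the problem with $\Phi=\Phi_k(\zeta)$ has a solution $\zeta\in C([a,T];H)$ for which \eqref{mono} is constant. We recall the classical argument. Mollify the minimal selections at scale $1/N$, as in \cite{BGMS}, and solve the Galerkin system in an $N$-dimensional subspace of $V_\infty$. Testing with $\zeta^N$ bounds $\zeta^N$ in $L^\infty(a,T;H)\cap\VV$ and $\sigma^N$ in $\YY^*$. A subsequence converges as in \eqref{conv}. Since $W^{1,r}(\Omega)$ is compact in $L^1(\Omega)$, it also converges in $L^1((a,T)\times\Omega)$, which identifies the limit of the flux. The limit has $\pt\zeta\in\VV^*$ and so satisfies the energy identity. Comparing the identities gives $\limsup\int_a^T[\sigma^N,L\zeta^N]\le\int_a^T[\sigma,L\zeta]$, and Minty's argument yields $\sigma\in\cM L(\zeta+\psi)$. This settles the case $\kappa=0$.

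In general, let $\iota_k(t)=\int_\Omega(1-\phi(|\zeta|^2/k))|\zeta|^2$. Choose $k_1$ with $\iota_{k_1}(a)<\e/4$, and follow the solution of level $k_1$ up to the first time $a_1$ at which $\iota_{k_1}=\e/4$. Continue from $\zeta(a_1)$ with a level $k_2\ge k_1+1$ for which $\iota_{k_2}(a_1)<\e/4$, and so on. The energy bounds are independent of the levels.

Suppose that $T$ is not reached in finitely many steps. Then $a_j\uparrow a_\infty\le T$, and by the equation $\zeta(t)$ has a weak limit $\zeta(a_\infty)$ as $t\uparrow a_\infty$. The sets $A_j=\{|\zeta(a_j)|^2>k_j\}$ have measure tending to zero, and $\int_{A_j}|\zeta(a_j)|^2\ge\e/4$. Since $\zeta(a_j)1_{\Omega\setminus A_j}\tow\zeta(a_\infty)$, the function \eqref{mono} drops by at least $\e/8$ at $a_\infty$. We restart the procedure from $\zeta(a_\infty)$; if $a_\infty=T$, we simply set $\Phi(T)=\kappa\,\zeta(T)\otimes\zeta(T)$. The energy bounds also bound \eqref{mono} from below, so only finitely many restarts occur.
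\end{proof}

\subsection{Restoring the constitutive equations}
If $u=(1-\theta)U+\theta y$ with $0<\theta<1$, then for any $\sigma$ and $\Sigma$
\begin{equation}\label{id}
[\sigma-(1-\theta)\Sigma,Ly]+(1-\theta)[\Sigma,LU]=[\sigma,Lu]+\frac{1-\theta}\theta[\sigma-\Sigma,L(u-U)],
\end{equation}
as one checks by inserting $y=U+(u-U)/\theta$. If $\sigma\in\cM Lu$ and $\Sigma\in\cM LU$, the last term is nonnegative. This identity is our substitute for convexity.

\begin{lemma}\label{correct}
For all $M,\delta>0$ there is $\e>0$ with the following property. Let $\bU=(U,\Sigma,\Phi)$ satisfy {\rm(a)}, {\rm(b)} and $\pt U+L^*\Sigma+\diver\Phi=b+f$. Assume that $f=0$ and $\Sigma\in\cM LU$ on $(0,a)$, that
\[
\sup_t(\|U\|_2+\|\Phi\|_1)+\|U\|_\VV+\|\Sigma\|_{\YY^*}\le M,
\]
and that, for some $\hat\sigma\in\cM\hat\xi$,
\[
\|f\|_{\VV^*}+\|\Sigma-\hat\sigma\|_{\YY^*}+\|LU-\hat\xi\|_\YY\le\e .
\]
Then there is a subsolution $\bu$, equal to $\bU$ on $[0,a]$, with $\|u\|_\VV+\|\sigma\|_{\YY^*}\le C(M)$ and, for all $t$,
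\[
\|u-U\|_2+\|F-\Phi\|_1+|m_\bu-m_\bU|\le\delta,\qquad W_\bu\le W_\bU+\delta,\qquad\cE_\bu\le\cE_\bU+\delta .
\]
\end{lemma}

\begin{proof}
Let $\theta\in(0,\frac12)$ be constant and $\e=\theta^2$. Apply Lemma~\ref{approx} with
\[
\kappa=0,\qquad\psi=(1-\theta)U,\qquad\zeta_a=\theta U(a),\qquad h=(1-\theta)(L^*\Sigma-f)+\theta b .
\]
On $(a,T]$ put $u=\zeta+(1-\theta)U$ and $F=(1-\theta)\Phi$. Adding the equations shows that $\bu=(u,\sigma,F)$ is a subsolution. Divide the energy identity for $\zeta$ by $\theta$ and use \eqref{id} with $y=\zeta/\theta$. This gives
\begin{align*}
\frac{\|\zeta(t)\|_2^2}{2\theta}+W_\bu(t)={}&W_\bU(t)-\theta\big(W_\bU(t)-W_\bU(a)\big)+\frac\theta2\|U(a)\|_2^2\\
&-\frac{1-\theta}\theta\int_a^t\big([\sigma-\Sigma,L(u-U)]+\langle f,\zeta\rangle\big).
\end{align*}
Put $N=\|u\|_\VV+\|\sigma\|_{\YY^*}$. Since $[\sigma-\hat\sigma,Lu-\hat\xi]\ge0$, the last integral is at least $-C(M)\e(1+N)$. Hence
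\[
\frac{\|\zeta(t)\|_2^2}{2\theta}+W_\bu(t)\le W_\bU(t)+C(M)\,\theta\,(1+N).
\]
By (A3) and Young's inequality, $N\le C(M)$ and $\sup_t\|\zeta\|_2^2\le C(M)\theta$. Thus $\|u-U\|_2\le C(M)\sqrt\theta$ and $W_\bu\le W_\bU+C(M)\theta$. All the assertions follow for small $\theta$.
\end{proof}

\subsection{Identification of the nonlinearities}
The truncation lemma used in \cite{BMM23} requires the convective flux to converge in $L^{1+\e}$. We have only convergence in $L^1$, so a different argument is needed.

\begin{lemma}\label{closure}
Let subsolutions $\bu_j$ with $\cE_j\le E_0+1$ satisfy \eqref{conv}. Let $Q'=(0,T')\times\Omega$ with $T'\le T$, and assume that $u_j\to u$ in $L^2(Q')$ and $F_j\to F$ in $L^1(Q')$. Then $(u,\sigma,F)$ satisfies {\rm(c)} on $(0,T')$, and
\begin{equation}\label{lsc}
W(t)-W(t')\le\liminf_j\big(W_j(t)-W_j(t')\big)\qquad(0\le t'\le t\le T').
\end{equation}
\end{lemma}

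\begin{proof}
The linear equation passes to the limit. Once $\sigma\in\cM Lu$ is known, \eqref{lsc} follows from $[\sigma_j-\sigma,Lu_j-Lu]\ge0$.

\emph{The boundary.} The trace operator $W^{1,r}(\Omega)\to L^1(\partial\Omega)$ is compact, so the traces of $u_j$ converge in $L^1((0,T')\times\partial\Omega)$. By Egorov's theorem a subsequence converges uniformly off a set of arbitrarily small measure. There the inequalities $(s_j-\hat s)\cdot(u_j-\hat u)\ge0$, with $(\hat s,\hat u)\in\cB$, pass to the weak limit. Maximality gives $(s,u)\in\cB$ a.e.

\emph{The bulk.} Put $z_j=u_j-u$, $X_j=\nabla z_j$ and $Y_j=S_j-S$. Let $\nu$ be the Young measure of a subsequence of $(X_j,Y_j)$. It has mean zero, and $\langle\nu,|X|^r+|Y|^{r'}\rangle\in L^1(Q')$. It suffices to prove that
\begin{equation}\label{dc}
\langle\nu,Y:X\rangle\le0\quad\text{a.e.\ in }Q'.
\end{equation}
Indeed, for $(\hat S,\hat D)\in\cA$ we then have
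\[
(S-\hat S):(Du-\hat D)\ge\big\langle\nu,(S+Y-\hat S):(Du+X-\hat D)\big\rangle\ge0,
\]
and (A2) applies.

Fix $\lambda\ge1$ and put $\kappa=\lambda^{r-2}$. Let $T_\lambda$ be the radial projection onto the ball of radius $\lambda$. Define the following weakly null sequences on $Q'$, extended by zero:
\begin{gather*}
\tilde X_j=T_\lambda X_j-\langle\nu,T_\lambda X\rangle,\qquad\tilde Y_j=T_{\lambda^{r-1}}Y_j-\langle\nu,T_{\lambda^{r-1}}Y\rangle,\\
f_j=\kappa^{-1}\tilde Y_j-\tilde X_j,\qquad f_j'=\kappa^{-1}(Y_j+F-F_j)-X_j-f_j .
\end{gather*}
The number $\delta_\lambda=\int_{Q'}\langle\nu,|X|^r1_{|X|>\lambda}+|Y|^{r'}1_{|Y|>\lambda^{r-1}}\rangle$ tends to zero as $\lambda\to\infty$. Since $\nu$ has mean zero and $(2-r)r'=r'-r$, we have
\begin{equation}\label{tails}
\begin{gathered}
\limsup_j\big(\|X_j-\tilde X_j\|_{L^1(Q')}+\|f_j'\|_{L^1(Q')}\big)\le C\lambda^{1-r}\delta_\lambda,\\
\|\tilde X_j\|_{L^{r'}(Q')}^{r'}+\|f_j\|_{L^{r'}(Q')}^{r'}\le C\lambda^{r'-r}.
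\end{gathered}
\end{equation}

Let $w=\mathcal Sf$ be the solution on $(0,T')\times\R^d$ of
\[
\pt w-\kappa\Delta w+\nabla\pi=\kappa\diver f,\qquad\diver w=0,\qquad w(0)=0 .
\]
For $\kappa=1$, the operator $\mathcal S$ is convolution with first derivatives of the Oseen tensor $O$. For $t>0$ this tensor obeys the classical bounds $|\pt^l\nabla^kO|\le C(|x|^2+t)^{-l-(d+k)/2}$; see \cite{Sol}. So the kernel of $\mathcal S$ is integrable on $(0,T')\times\R^d$, and $\nabla\mathcal S$ is a parabolic Calder\'on--Zygmund operator. In particular $\nabla\mathcal S$ is bounded on $L^p$, $1<p<\infty$, and of weak type $(1,1)$. Rescaling time shows that these bounds do not depend on $\kappa$.

Put $w_j=\mathcal Sf_j$ and $w_j'=\mathcal Sf_j'$. Convolution with an integrable kernel is locally compact, so $w_j\to0$ in $L^2(Q')$ and $w_j'\to0$ in $L^1(Q')$. The field $z_j$ solves the same Stokes system in $Q'$ with $f=f_j+f_j'$. Therefore $o_j=z_j-w_j-w_j'$ is solenoidal, tends to zero in $L^1(Q')$, and its curl solves the heat equation. Interior estimates for the heat and Laplace equations give $\nabla o_j\to0$ in $L^1_{\rm loc}(Q')$.

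Fix $0\le\phi\in C_0^\infty(Q')$ and let $K$ be its support. In $Q'$,
\[
Z_j:=\nabla w_j-\tilde X_j=(X_j-\tilde X_j)-\nabla w_j'-\nabla o_j .
\]
In particular $\nabla w'_j\in L^1_{\rm loc}(Q')$, and the weak type bound applies to it by mollification and Fatou's lemma. From the second expression for $Z_j$ and \eqref{tails},
\[
\limsup_j\|Z_j/\lambda\|_{L^{1,\infty}(K)}\le C\lambda^{-r}\delta_\lambda .
\]
From the first expression, $\|Z_j/\lambda\|_{L^{r'}(K)}^{r'}\le C\lambda^{-r}$. Split the distribution function of $Z_j/\lambda$ at a height $A>0$. For $1<p<r'$ this gives
\[
\limsup_j\int_K|Z_j|^p\le C\lambda^{p-r}\big(A^{p-1}\delta_\lambda+A^{p-r'}\big).
\]
We take $p=r$ and $p=2$, and let first $\lambda$ and then $A$ tend to infinity. The result is
\begin{equation}\label{Zsmall}
\lim_{\lambda\to\infty}\limsup_j\int_K\big(|Z_j|^r+\kappa|Z_j|^2\big)=0 .
\end{equation}

Finally, $\pt w_j+\nabla\pi_j=\diver(\tilde Y_j+\kappa Z_j)$, where $\pi_j$ and $Z_j$ are bounded in $L^2$ for fixed $\lambda$. Test this equation with $\phi w_j$. Since $w_j\to0$ in $L^2(Q')$,
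\[
\int_{Q'}\phi\,(\tilde Y_j+\kappa Z_j):(\tilde X_j+Z_j)\to0 .
\]
The quantities $\|\tilde Y_j\|_{L^{r'}(Q')}$ and $\kappa\|\tilde X_j\|_{L^2(Q')}^2$ are bounded independently of $j$ and $\lambda$. So \eqref{Zsmall} gives
\[
\limsup_{\lambda\to\infty}\lim_j\int_{Q'}\phi\,\tilde Y_j:\tilde X_j\le0 .
\]
By dominated convergence the left-hand side equals $\int_{Q'}\phi\langle\nu,Y:X\rangle$. This proves \eqref{dc}.
\end{proof}

\section{Perturbations by a travelling vortex}\label{S5}

The next lemma realizes a prescribed stress with almost the least possible kinetic energy. Only one vortex is present at any time, which keeps the gradient bounded in $L^{r_*}$.

\begin{lemma}\label{vortex}
For $\eta\in(0,1)$ there is $K_0(\eta)\ge0$, equal to $0$ if $r<r_*$, with the following property. Let $J$ be a compact interval, let $R\in L^1(\Omega;\R^{d\times d}_{\rm sym})$ be positive semidefinite, and let $\mu=\int_\Omega\tr R>0$. Then there are solenoidal fields $w_j$, symmetric fields $\cR_j\in C(J;L^1)$, and $f_j\to0$ in $L^2(J\times\Omega)$, such that
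\begin{equation}\label{weq}
\pt w_j+\diver(w_j\otimes w_j-R+\cR_j)=f_j\quad\text{on }J .
\end{equation}
Each $w_j$ is Lipschitz in time, smooth and compactly supported in $\Omega$, and zero at the ends of $J$. Uniformly on $J$,
\begin{gather*}
\|\cR_j\|_1\le C\eta\mu+o(1),\qquad\|w_j\|_2^2\le(1+C\eta)\mu+o(1),\\
\|\nabla w_j\|_r^r\le K_0(\eta)\mu^{r/2}+o(1),\qquad\|w_j\|_{W^{1,1}(\Omega)}=o(1).
\end{gather*}
Moreover $\int_J\|w_j\|_2^2\ge(1-C\eta)\mu|J|-o(1)$. The constant $C$ depends only on $d$.
\end{lemma}

\begin{proof}
For a function $f$ on $\R^d$ write $f_\ell=\ell^{-d/2}f(\cdot/\ell)$. Fix a radial $\beta\in C_0^\infty(B_1)$ with $\int\beta^2=1$. Fix $\gamma\in C_0^\infty(0,1)$ with $0\le\gamma\le1$ and $\int\gamma^2\ge1-\eta$. For $h>0$ put $\varrho=\eta h/(1+\|(\gamma^2)'\|_\infty)$.

\emph{Step 1: decomposition of $R$.} There are $h>0$, finitely many points $x_i$ with $B_{2h}(x_i)\Subset\Omega$, unit vectors $k_i$, and weights $\mu_i>0$ with $\sum\mu_i=\mu$, such that
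\[
\bar R:=\sum_i\mu_i\int_0^1\gamma(t)^2\beta_\varrho^2(\cdot-x_i-thk_i)\,dt\;k_i\otimes k_i
\]
satisfies $\|\bar R-R\|_1\le C\eta\mu$. To see this, approximate $R$ in $L^1$ by a finite sum of terms $a(x)\,k\otimes k$, with $0\le a\in C_c(\Omega)$ and total mass $\mu$. Convolve each $a$ with $\int_0^1\gamma^2\beta_\varrho^2(\cdot-thk)\,dt$. This kernel is supported in $B_{2h}$ and has mass in $[1-\eta,1]$. Take $h$ small and replace the convolutions by Riemann sums.

\emph{Step 2: the profile.} We describe the construction for the direction $e_1$; other directions follow by rotation. Let $\lambda=\eta^{-2}$ and
\[
\chi=\sqrt2\,\lambda^{-3}\beta\cos(\lambda x_2),\qquad V=e_1\partial_2\chi-e_2\partial_1\chi,\qquad U=\Delta V=2\diver DV .
\]
Then $\diver U=0$ and, uniformly,
\[
U=\sqrt2\,\beta\sin(\lambda x_2)e_1+O(\lambda^{-1}),\qquad|DV|+|\partial_1DV|=O(\lambda^{-1}).
\]
With $\Theta=(2\lambda)^{-2}\beta^2\cos(2\lambda x_2)$, the tensor
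\[
A=\partial_2^2\Theta\,e_1\otimes e_1-\partial_1\partial_2\Theta\,(e_1\otimes e_2+e_2\otimes e_1)+\partial_1^2\Theta\,e_2\otimes e_2
\]
is divergence-free and has zero mean. Moreover,
\begin{equation}\label{UU}
U\otimes U=\beta^2e_1\otimes e_1+A+O(\lambda^{-1}).
\end{equation}
All these fields are supported in $B_1$, and $\|U\|_2^2=1+O(\lambda^{-1})$.

\emph{Step 3: one passage.} Given a duration $\tau$ and a starting point $x_0$, put
\[
c=h/\tau,\qquad x(t)=x_0+cte_1,\qquad\alpha(t)=\sqrt\mu\,\gamma(t/\tau),
\]
and define $\ell$ by $c\,\ell^{d/2}=\sqrt\mu/\eta$. Then $\ell\to0$ as $\tau\to0$, and we assume $\ell\le\varrho$.

The function $\beta_\ell^2-\beta_\varrho^2$ is radial and has zero mean. It therefore equals $\Delta\Psi$ for a radial $\Psi\in C_0^\infty(B_\varrho)$ with $|\nabla\Psi|\le C|x|^{1-d}$. The field $Z=e_1\Delta\Psi-\nabla\partial_1\Psi$ is solenoidal. By the Calder\'on--Zygmund inequality, $\|Z\|_2\le C\ell^{-d/2}$ and $\|\nabla Z\|_p\le C_p\ell^{d/p-d-1}$ for $1<p<\infty$. Set
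\[
w(t,x)=\big(\alpha U_\ell+c^{-1}\alpha^2Z\big)(x-x(t)).
\]
The second summand has $L^2$ norm at most $C\eta\sqrt\mu$. Thus
\begin{equation}\label{wb}
\big|\|w\|_2-\alpha\big|\le C\eta\sqrt\mu,\qquad\|\nabla w\|_p\le C(\eta,p)\sqrt\mu\;\ell^{\,d/p-d/2-1}.
\end{equation}
The last exponent is positive for $p<r_*$ and zero for $p=r_*$.

We compute modulo gradients of compactly supported functions, with all profiles evaluated at $x-x(t)$:
\begin{align*}
\pt w=\diver\Big(&2\alpha'\ell\,(DV)_\ell-2c\alpha\,(\partial_1DV)_\ell+c^{-1}(\alpha^2)'(e_1\otimes\nabla\Psi+\nabla\Psi\otimes e_1)\\
&-\alpha^2(\beta_\ell^2-\beta_\varrho^2)\,e_1\otimes e_1\Big).
\end{align*}
The $L^1$ norms of the first three tensors are bounded, respectively, by
\[
C(\eta)\mu\,\ell/h,\qquad C\mu/(\eta\lambda)=C\eta\mu,\qquad C\mu\|(\gamma^2)'\|_\infty\,\varrho/h\le C\eta\mu .
\]
By \eqref{UU}, $w\otimes w$ is the sum of $\alpha^2\beta_\ell^2e_1\otimes e_1$, a divergence-free tensor, and a tensor of $L^1$ norm at most $C\eta\mu$. The terms containing $\beta_\ell^2$ cancel, and we obtain
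\begin{equation}\label{pass}
\pt w+\diver(w\otimes w+\cR)=\diver\big(\alpha^2\beta_\varrho^2(x-x(t))\,e_1\otimes e_1\big).
\end{equation}
Here $\cR$ is symmetric and $\sup_t\|\cR\|_1\le C\eta\mu+o(1)$ as $\tau\to0$. All terms vanish near $t=0$ and $t=\tau$.

\emph{Step 4: averaging in time.} Divide $J$ into $j$ equal periods, and divide each period into consecutive intervals of relative lengths $\mu_i/\mu$. On the $i$th interval perform a passage from $x_i$ in the direction $k_i$. The tensors on the right of \eqref{pass} combine into a periodic field $\Xi_j$ whose average over each period is $\bar R$. The functions $\diver(\Xi_j-\bar R)(t)$ lie in a compact subset of $L^2(\Omega)$ that does not depend on $j$.

Let $\Pi_N$ be orthogonal projections onto finite-dimensional spaces of smooth, compactly supported solenoidal fields, converging strongly to the projection $\Pi$ of $L^2$ onto $H$. Add to $w$ the corrector
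\[
-\int_{\min J}^t\Pi_N\diver(\Xi_j-\bar R).
\]
It vanishes at the end of each period. For fixed $N$ it tends to zero in $C(J;C^1(\overline\Omega))$, and this remains true if $N=N_j\to\infty$ slowly enough. Call the sum $w_j$ and put $f_j=(\Pi-\Pi_{N_j})\diver(\Xi_j-\bar R)$. We obtain \eqref{weq} after absorbing $R-\bar R$ and the quadratic terms containing the corrector into $\cR_j$. The estimates follow from \eqref{wb}, used with $p=r$ and with some $p\in(1,r_*)$, together with Poincar\'e's inequality.
\end{proof}

\begin{proposition}\label{step}
For $\eta\in(0,\frac14]$ there is $K(\eta)\ge0$, equal to $0$ if $r<r_*$, with the following property. Let $\bu$ be a subsolution and $a\in[0,T)$. On $[a,T]$ let $\mu\ge m$ be bounded and continuous at a.a.\ $t$, and let $\eta$ be a step function with values in $(0,\frac14]$. Let $\e>0$, and let $\mathcal O$ be a weak neighbourhood of $(u,L^*\sigma)$ in $\VV\times\VV^*$.

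Then there are a set $\mathcal T\subset(a,T)$ with $|(a,T)\setminus\mathcal T|\le\e$ and a subsolution $\tilde\bu$, equal to $\bu$ on $[0,a]$, with $(\tilde u,L^*\tilde\sigma)\in\mathcal O$. With $\chi=1_{\mathcal T}$, they satisfy, for all $t\in[a,T]$,
\begin{gather}
\tilde m\le\chi\eta\mu+(1-\chi)m+\e,\label{s1}\\
\max\big\{\|\tilde u\|_2^2-\|u\|_2^2,\ \|\tilde u-u\|_2^2\big\}\le\chi(1+\eta)\mu+\e,\label{s2}\\
\tilde W\le W+\int_a^t\chi K(\eta)\mu^{r/2}+\e,\label{s3}
\end{gather}
and also
\begin{equation}\label{s4}
\int_a^T\|\tilde u-u\|_2^2\ge\int_a^T(1-\eta)\mu-\e .
\end{equation}
\end{proposition}

\begin{proof}
Let $\e'\le\e$ be small. By (b) and Vitali's covering theorem, we can choose finitely many disjoint compact intervals $J_i\subset(a,T)$ whose union $\mathcal T$ misses measure at most $\e'$. We may require that on each $J_i$ the function $\eta$ is constant and $u$, $F$ and $\mu$ oscillate by at most $\e'$.

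Pick $t_i\in J_i$. By the definition of $|\cdot|_*$, adding a scalar function times the identity turns $(F-u\otimes u)(t_i)$ into a field $R_i\ge0$ with $\int_\Omega\tr R_i=\mu(t_i)$. Apply Lemma~\ref{vortex} to $R_i$ on $J_i$, with $\eta/C$ in place of $\eta$ for a large $C=C(d)$. If $\mu(t_i)=0$, take all its fields to be zero. Extend $w_j$, $\cR_j$, $f_j$ and $R:=R_i$ by zero off $\mathcal T$.

We next adjust the stress. Put
\[
A_j=\{|Dw_j|>1+|Du|\},\qquad\hat\xi_j=Lu+(1_{A_j}Dw_j,0).
\]
Let $\hat S_j$ be the minimal selection at $Du+Dw_j$ on $A_j$, and $\hat S_j=S$ elsewhere. Then $\hat\sigma_j=(\hat S_j,s)\in\cM\hat\xi_j$. Since $Dw_j\to0$ in measure, dominated convergence gives $\|L(u+w_j)-\hat\xi_j\|_\YY\to0$.

We also have $|\hat S_j-S|\le C|Dw_j|^{r-1}$. So $\hat S_j-S$ is bounded in $L^{r'}(Q)$ and tends to zero in $L^\infty(0,T;L^1)$. Mollifying it in time and multiplying by $\chi$, we obtain $N_j$, piecewise continuous into $L^1$, with
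\[
\sup_t\|N_j\|_1\to0,\qquad\|N_j-(\hat S_j-S)\|_{L^{r'}(Q)}\to0 .
\]
Define the triple $\bU_j$ by
\[
U_j=u+w_j,\qquad\Sigma_j=\sigma+(N_j,0),\qquad\Phi_j=F+w_j\otimes w_j-R+\cR_j+N_j .
\]
It solves the momentum equation with the force $b+f_j$. It satisfies the hypotheses of Lemma~\ref{correct} with $M$ independent of $j$ and with errors tending to zero. That lemma gives subsolutions $\tilde\bu_j$, with tolerances $\delta_j\to0$. It therefore suffices to check \eqref{s1}--\eqref{s4} for $\bU_j$, with $\e'$ small and then $j$ large.

On $J_i$,
\[
\Phi_j-U_j\otimes U_j=(F-u\otimes u-R_i)+\cR_j+N_j-u\otimes w_j-w_j\otimes u .
\]
The first bracket is $O(\e')$ in $L^1$. The field $w_j(t)$ is bounded in $L^2$ and tends to zero in $L^1$, uniformly in $t$, while $\|u(t)-u(t_i)\|_2\le\e'$. Hence $\int_\Omega|u||w_j|\le C\e'+o(1)$. Together with Lemma~\ref{vortex} this gives \eqref{s1}, \eqref{s2} and \eqref{s4}.

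Next, $w_j\tow0$ in $\VV$, and $0\le\hat S_j:(Du+Dw_j)\le C|Dw_j|^r$ on $A_j$. Since $S:Du\ge0$, we have, uniformly in $t$,
\[
W_{\bU_j}(t)=\int_0^t\big([\hat\sigma_j,\hat\xi_j]-\langle b,u\rangle\big)+o(1)\le W(t)+C\int_0^t\|\nabla w_j\|_r^r+o(1).
\]
This gives \eqref{s3}.

Finally, $\tilde u_j\tow u$ in $\VV$ and $N_j\tow0$ in $L^{r'}(Q)$. The sequence
\[
L^*(\tilde\sigma_j-\Sigma_j)=-\pt(\tilde u_j-U_j)-\diver(\tilde F_j-\Phi_j)-f_j
\]
is bounded in $\VV^*$ and tends to zero on the dense set $C_0^1(0,T)\otimes V_\infty$. So $(\tilde u_j,L^*\tilde\sigma_j)\in\mathcal O$ for large $j$.
\end{proof}

\section{Proof of the main result}\label{Sect6}\label{S6}

Apply Lemma~\ref{approx} with $a=0$, $\zeta_a=v_0$, $\psi=0$, $h=b$, $\kappa=1$ and $\e=1/n$. This gives subsolutions
\begin{equation}\label{vn}
(v^n,\sigma_v^n,F_v^n)\quad\text{with $E$ nonincreasing and }m\le C/n .
\end{equation}
We may assume that they converge in the sense of \eqref{conv}, and we call the limit velocity $v^\infty$. We pass to further subsequences without comment.

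\subsection{Mixing two approximations}\label{mix}
For fixed $\alpha$, compactness gives $P_\alpha(v^n-v^\infty)\to0$ in $L^2(Q)$. So we can choose $\alpha_n\to0$ so slowly that
\begin{equation}\label{vbar}
\bar v^n:=P_{\alpha_n}v^n\to v^\infty\quad\text{strongly in }L^2(Q).
\end{equation}
Let $\theta(t)=\frac14+\frac t{4T}$. Apply Lemma~\ref{approx} once more, now with $a=0$, $\e=1/n$ and
\[
\zeta_a=\theta(0)v_0,\qquad\psi=(1-\theta)v^n,\qquad\kappa=1/\theta,\qquad h=(1-\theta)L^*\sigma_v^n+\theta b+\theta'\bar v^n .
\]
Call the result $(\theta y^n,\sigma^n,\Phi^n)$, and put
\[
u^n=(1-\theta)v^n+\theta y^n,\qquad F^n=(1-\theta)F_v^n+\Phi^n-\theta'\alpha_nD\bar v^n .
\]
Adding the two equations leaves the residual $\theta'(\bar v^n-v^n)$. By \eqref{Pa} it is absorbed by the last term of $F^n$. Thus $\bu^n=(u^n,\sigma^n,F^n)$ is a subsolution. Uniformly in time, up to $o(1)$ in $L^1(\Omega)$,
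\begin{equation}\label{Rn}
F^n-u^n\otimes u^n=\theta(1-\theta)(y^n-v^n)\otimes(y^n-v^n).
\end{equation}

We drop the index $n$ for the energy computation. By \eqref{mono}, in the sense of measures,
\begin{align*}
\frac d{dt}\frac{1-\theta}2\|v\|_2^2&\le-\frac{\theta'}2\|v\|_2^2+(1-\theta)\big(\langle b,v\rangle-[\sigma_v,Lv]\big),\\
\frac d{dt}\frac\theta2\|y\|_2^2&\le-\frac{\theta'}2\|y\|_2^2+\theta'(\bar v,y)+\theta\langle b,y\rangle-[\sigma-(1-\theta)\sigma_v,Ly].
\end{align*}
We add these inequalities and use \eqref{id}, whose last term is nonnegative. Since $0\le P_\alpha\le I$,
\[
\|v\|_2^2+\|y\|_2^2-2(\bar v,y)=\|y-\bar v\|_2^2+\|v\|_2^2-\|\bar v\|_2^2\ge\|y-\bar v\|_2^2+\|v-\bar v\|_2^2 .
\]
It follows that
\begin{equation}\label{gain}
\frac{1-\theta}2\|v^n\|_2^2+\frac\theta2\|y^n\|_2^2+W^n+\rho^n\quad\text{is nonincreasing and equals $E_0$ at }t=0,
\end{equation}
where
\[
\rho^n(t)=\frac1{8T}\int_0^t\big(\|y^n-\bar v^n\|_2^2+\|v^n-\bar v^n\|_2^2\big).
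\]
The first two terms in \eqref{gain} add up to $\frac12\|u^n\|_2^2+\frac12\theta(1-\theta)\|y^n-v^n\|_2^2$. So \eqref{Rn} gives $\cE^n\le E_0-\rho^n+o(1)$.

By \eqref{apriori} the $\rho^n$ are uniformly Lipschitz. We may assume that they converge uniformly to a nondecreasing function $\rho$, and that $\bu^n$ converges to $(u,\sigma)$ as in \eqref{conv}. Let $t_*=\max\{t:\rho(t)=0\}$. We have reached the dichotomy announced in Sect.~\ref{S1}. First,
\begin{equation}\label{d1}
\cE^n\le E_0-\rho+o(1)\ \text{ uniformly on }[0,T],\qquad\rho>0\text{ on }(t_*,T].
\end{equation}
Second, by \eqref{vbar} and \eqref{Rn},
\begin{equation}\label{d2}
v^n,\,y^n,\,u^n\to u\ \text{ in }L^2((0,t_*)\times\Omega),\qquad F^n\to u\otimes u\ \text{ in }L^1((0,t_*)\times\Omega).
\end{equation}

\subsection{Gluing the approximations}
The term $o(1)$ in \eqref{d1} is not dominated by $\rho$ near $t_*$. We therefore use finer and finer approximations as $t\downarrow t_*$.

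\begin{lemma}\label{glue}
Let subsolutions $\bu^n$ satisfy \eqref{conv} and $\cE^n\le E_0-\rho+o(1)$ uniformly, where $\rho\ge0$. Let $t_*\in[0,T)$. Assume that $u^n\to u$ in $L^2$ and $F^n\to u\otimes u$ in $L^1$ on $(0,t_*)\times\Omega$, and that $u$ is strongly continuous at a.a.\ $t<t_*$.

Then there are times $T=t_0>t_1>\dots$, with $0<t_k-t_*\le4^{-k}$ for $k\ge1$, having the following property. For any numbers $\delta_k>0$ there is a subsolution that equals $(u,\sigma,u\otimes u)$ on $[0,t_*]$ and satisfies
\[
\cE\le E_0-\rho+\delta_k\quad\text{on }I_k:=(t_{k+1},t_k].
\]
If $m^n\to0$ uniformly, one can also require $\int_{I_k}m\le\delta_k$.
\end{lemma}

\begin{proof}
By Helly's theorem, we may assume that the nondecreasing functions $\int_0^t[\sigma^n,Lu^n]$ converge at every $t$. Then so do the $W^n$. For $k\ge1$ we take $t_k$ among the continuity points of the limit.

\emph{One transition.} Fix $k\ge1$ and $\delta>0$. We claim that there are $N$ and $\tau<\min\{\delta,t_k-t_{k+1}\}$ such that the following holds, with $J=[t_k-\tau,t_k]$. Let $n,n'\ge N$, and let $\bU$ be any subsolution with $\cE_\bU\le E_0+1$ that equals $\bu^n$ on $[0,t_k]$. Then there is a subsolution $\bU'$ such that
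\begin{itemize}
\item $\bU'=\bu^{n'}$ on $[0,t_k-\tau]$;
\item $\cE_{\bU'}\le\max\{\cE^n,\cE^{n'}\}+\delta$ on $J$, and $m_{\bU'}\le m^{n'}$ before $J$;
\item on $(t_k,T]$ we have $\cE_{\bU'}\le\cE_\bU+\delta$, and the velocities, fluxes and functions $m$ of $\bU'$ and $\bU$ differ by at most $\delta$.
\end{itemize}

Let $\chi$ increase affinely from $0$ to $1$ on $J$, and put $z=u^n-u^{n'}$. Consider the triple that equals $\bu^{n'}$ before $J$, equals $\bU$ after $J$, and on $J$ is
\[
\chi\bu^n+(1-\chi)\bu^{n'}+(0,0,\tau^{-1}\alpha DP_\alpha z).
\]
By \eqref{Pa} it solves the momentum equation with the additional force $f=\tau^{-1}1_JP_\alpha z$. Given $\e>0$, we make three choices, in this order.
\begin{enumerate}
\item Choose $\tau$ so that $\|1_J\sigma^n\|_{\YY^*}+\|1_Ju^n\|_\VV\le\e$ for all large $n$. This is possible by (A3) and the choice of $t_k$.
\item Choose $\alpha$ with $\sqrt\alpha\le\e\tau$.
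\item Choose $N$ so that (1) holds, $\|f\|_{L^2(Q)}\le\e$ and $|W^n(t_k)-W^{n'}(t_k)|\le\e$ for $n,n'\ge N$. This is possible because $P_\alpha$ is compact and $u^n(t)$ converges weakly for every $t$.
\end{enumerate}
The function $W$ of the new triple then differs by $O(\e)$ from both $W^n$ and $W^{n'}$ on $J$, and from $W_\bU$ after $J$. By \eqref{convex}, its function $\cE$ is at most $\max\{\cE^n,\cE^{n'}\}+C\e$ on $J$.

Now apply Lemma~\ref{correct} with $a=t_k-\tau$. We take $(\hat\sigma,\hat\xi)=(0,0)$ on $J$; elsewhere the constitutive equations already hold. By \eqref{apriori} the constant $M$ depends only on the data. So $\e$, and with it $\tau$ and $N$, can be chosen independently of $\bU$. This proves the claim.

\emph{Iteration.} Choose a decreasing sequence $\delta_k'>0$ such that $\sum_{j\ge k}\delta'_j$ is a sufficiently small multiple of $\min\{\delta_k,1\}$ for every $k$. Let $N_k$ be given by the claim for $t_k$ and $\delta_k'$. Choose an increasing sequence $n_k\ge\max_{1\le j\le k+1}N_j$. Take it so large that, for $n\ge n_k$, the $o(1)$ in the hypothesis is at most $\delta'_{k+1}$. If $m^n\to0$ uniformly, require the same of $\sup_tm^n$.

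Put $\bU_0=\bu^{n_0}$. Let $\bU_k$ arise from $\bU_{k-1}$ by the transition at $t_k$, with $n=n_{k-1}$ and $n'=n_k$. For $j\ge k$ the asserted bounds on $I_k$ then hold for $\bU_j$. For the bound on $\int_{I_k}m$ we use that $m\le C_0$ on the transition interval, whose length is at most $\delta'_k$.

The velocities and fluxes of $\bU_j$ converge uniformly on each $[t_k,T]$, so their limits are continuous at a.a.\ $t>t_*$. On $[0,t_*]$ we have $\bU_j=\bu^{n_j}$. In view of \eqref{apriori}, Lemma~\ref{closure} applies on $(0,T)$. It shows that the limit is a subsolution, and the bounds persist by \eqref{lsc}.
\end{proof}

\subsection{The case $r<r_*$}
For $t_*\in[0,T]$ let $\mathcal X(t_*)$ be the set of subsolutions with
\[
\cE\le E_0\text{ on }[0,T],\qquad E=E_0\text{ a.e.\ in }(0,t_*),\qquad\sup_{[a,T]}\cE<E_0\text{ for all }a\in(t_*,T).
\]

\emph{Step 1: $\mathcal X(t_*)$ is nonempty for some $t_*$.} Let $t_*$, $u$ and $\sigma$ be as in Sect.~\ref{mix}. By \eqref{d2} and Lemma~\ref{closure}, $(u,\sigma,u\otimes u)$ satisfies (c) on $(0,t_*)$.

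We may assume that $v^n(t')$ and $y^n(t')$ converge strongly to $u(t')$ for all $t'$ in a set $\mathcal Z\subset[0,t_*]$ of full measure containing $0$. Then \eqref{gain} and \eqref{lsc} give
\[
E(t)\le E(t')\qquad\text{for }t'\in\mathcal Z\text{ and }t\in[t',t_*].
\]
The monotone function $E|_{\mathcal Z}$ is continuous off a countable set. At each of its continuity points in $(0,t_*)$, the function $\|u\|_2$ is upper semicontinuous, so the weakly continuous function $u$ is strongly continuous there.

Suppose first that $E(t^\circ)<E_0$ for some $t^\circ\in\mathcal Z$ with $t^\circ<T$. Keep $(u,\sigma,u\otimes u)$ on $[0,t^\circ]$. Continue it from $u(t^\circ)$ by Lemma~\ref{approx}, with $\psi=0$, $h=b$, $\kappa=1$ and $\e$ small compared with $E_0-E(t^\circ)$. The result lies in $\mathcal X(\inf\{t'\in\mathcal Z:E(t')<E_0\})$.

Otherwise $E=E_0$ a.e.\ in $(0,t_*)$. If $t_*=T$, then $(u,\sigma,u\otimes u)\in\mathcal X(T)$. If $t_*<T$, then \eqref{d1} and Lemma~\ref{glue} with $\delta_k=\rho(t_{k+1})/2$ give an element of $\mathcal X(t_*)$.

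Any element of $\mathcal X(T)$ has $m=0$ a.e.\ and is the solution we seek. So fix $t_*<T$ with $\mathcal X:=\mathcal X(t_*)\ne\emptyset$.

\emph{Step 2: closing the energy gap.} Put $I(\bu)=\int_0^T(E_0-E)$. On $\mathcal X$ we have $I\ge\frac12\int_0^Tm\ge0$. Note that
\[
\int_0^TW=\int_0^T(T-t)\big([\sigma,Lu]-\langle b,u\rangle\big).
\]
If $\sigma\in\cM Lu$ and $\sigma'\in\cM Lu'$, monotonicity therefore gives
\begin{equation}\label{slab}
I(\bu')+\tfrac12\|u'-u\|_{L^2(Q)}^2\le I(\bu)+\Lambda_\bu(\bu'),
\end{equation}
where
\[
\Lambda_\bu(\bu')=-\int_0^T\Big((u,u'-u)+(T-t)\big([\sigma'-\sigma,Lu]+[\sigma,L(u'-u)]-\langle b,u'-u\rangle\big)\Big).
\]
This is a weakly continuous affine function of $(u',L^*\sigma')\in\VV\times\VV^*$, and it vanishes at $\bu'=\bu$.

We claim that every weak neighbourhood of an element $\bu\in\mathcal X$ contains elements of $\mathcal X$ with arbitrarily small $I$. Choose $a>t_*$ close to $t_*$, and a small $\beta$ with $0<\beta<\inf_{[a,T]}(E_0-\cE)$. Apply Proposition~\ref{step} with
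\[
\mu=2(E_0-E-\beta)\ge m,
\]
a constant $\eta$, and the neighbourhood shrunk so that $\Lambda_\bu<\e$ on it. Since $K=0$, \eqref{s1}--\eqref{s3} give
\[
\tilde\cE\le E+(\tfrac12+\eta)\mu+2\e\le E_0-\beta/2\quad\text{on }[a,T]
\]
for small $\eta$ and $\e$. So $\tilde\bu\in\mathcal X$. By \eqref{slab} and \eqref{s4},
\[
I(\tilde\bu)\le C(a-t_*+\beta+\eta+\e),
\]
which proves the claim.

\emph{Step 3: the limit.} By the claim we can choose $\bu_k\in\mathcal X$ inductively so that
\[
I(\bu_k)\le1/k,\qquad\Lambda_{\bu_j}(\bu_k)<1/j\quad\text{for all }j<k .
\]
Indeed, the latter conditions are weakly open and hold at $\bu_{k-1}$. By \eqref{slab}, $\|u_k-u_j\|_{L^2(Q)}^2\le4/j$ for $j<k$. Thus $u_k\to v$ in $L^2(Q)$ for some $v$. Since $\int_0^Tm_k\le2/k$, also $F_k\to v\otimes v$ in $L^1(Q)$.

Lemma~\ref{closure} shows that the limit $(v,(S,s))$ satisfies \eqref{WF} and the constitutive equations. By \eqref{conv} and \eqref{lsc}, $E(t)\le E_0$ for every $t$. Finally, \eqref{slab} applied to $\bu_j$ and the limit gives $\int_0^T(E_0-E)\le2/j$ for all $j$. Hence $E=E_0$ a.e., which proves (i).

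\subsection{The case $r=r_*$}
We apply Lemma~\ref{glue} directly to the sequence \eqref{vn}, with $t_*=0$ and $\rho=0$. On $I_k$ put
\[
\eta=\eta_k:=\min\Big\{\frac14,\frac{\omega(t_{k+1})}{16C_0}\Big\}.
\]
For a subsolution define
\[
\cE^\sharp(t)=\cE(t)+2\eta(t)m(t)+2\int_0^tK(\eta)\,m^{r/2}.
\]
The numbers $\delta_k$ in Lemma~\ref{glue} may be chosen after the $\eta_k$. By Jensen's inequality, $\int_{I_k}m^{r/2}\le C\delta_k^{r/2}$. We therefore obtain a subsolution $\bu_1$ with $\cE_1^\sharp\le E_0+\omega/2$ on $(0,T]$.

Let $\bu_{j+1}$ arise from $\bu_j$ by Proposition~\ref{step}, with $a=t_j$, $\mu=m_j$ and a small $\e=\e_j\le4^{-j}$. On $[t_j,T]$, up to errors that vanish with $\e_j$, the estimates \eqref{s1}--\eqref{s3} have the following effects.
\begin{itemize}
\item The function $\cE$ increases by at most $\chi\eta m_j+\int_{t_j}^t\chi K(\eta)m_j^{r/2}$.
\item The term $2\eta m$ decreases by at least $2\chi\eta(1-\eta)m_j\ge\chi\eta m_j$.
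\item The integral in $\cE^\sharp$ decreases by at least $\int_{t_j}^t\chi K(\eta)m_j^{r/2}$, because $\eta^{r/2}\le\frac12$.
\end{itemize}
We can thus choose $\e_j$ so that $\cE_{j+1}^\sharp\le\cE_j^\sharp+2^{-j-1}\omega(t_j)$ on $[t_j,T]$. Nothing changes on $[0,t_j]$. Since $\omega$ is nondecreasing, $\cE_j\le\cE_j^\sharp\le E_0+\omega$ for all $j$. In particular \eqref{apriori} holds throughout.

By \eqref{s1}, \eqref{s2} and $t_j\le4^{-j}$,
\[
\int_0^Tm_{j+1}\le\frac14\int_0^Tm_j+C4^{-j},\qquad\|u_{j+1}-u_j\|_{L^2(Q)}^2\le2\int_0^Tm_j+C4^{-j}.
\]
Hence $\int_0^Tm_j\le Cj4^{-j}$, and the increments $u_{j+1}-u_j$ are summable in $L^2(Q)$. So $u_j\to v$ in $L^2(Q)$ and $F_j\to v\otimes v$ in $L^1(Q)$. Lemma~\ref{closure} yields \eqref{WF}, the constitutive equations, and $E(t)\le E_0+\omega(t)$ for every $t\in(0,T]$. This proves (ii).

\subsection{Attainment of the initial condition}
In both cases $v\in C_w([0,T];H)$ and $v(0)=v_0$. The time integral in \eqref{E} tends to zero as $t\to0_+$, and so does $\omega(t)$. The energy bound therefore gives $\limsup_{t\to0_+}\|v(t)\|_2\le\|v_0\|_2$. Thus $v(t)\to v_0$ strongly in $H$, and Theorem~\ref{main} is proved. \qed

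\section{Extensions, open problems and concluding remarks}\label{S7}

The vortices are supported inside $\Omega$, and no mollification in space is applied to the solution. For this reason the proof carries over to other boundary conditions. For perfect slip, or on the torus, one deletes the boundary component of $L$ and $\sigma$. For no slip one also replaces $V_\infty$ by the smooth, compactly supported solenoidal fields, and $V_r$ and $V_2$ by their closures. In particular, for the periodic power-law model of \cite{BMS} with $r<r_*$, every $L^2$ datum has a Leray--Hopf solution.

In case (i), convex integration acts only after the time $t_*$, and not at all if $t_*=T$. Where it does act, the energy identity is obtained by filling the gap with concentrated vortices, so the identity should not be read as a sign of regularity. We make no claim of uniqueness. We also do not obtain an integrable pressure, since $v\otimes v$ is controlled only in $L^\infty(0,T;L^1)$.

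Together with \cite[Theorem 5.1]{BMM23}, Theorem~\ref{main} gives weak solutions in the energy class for every $d\ge2$ and every $r>1$. It gives the exact energy inequality for every exponent except $r=r_*$. We have not been able to remove $\omega$ at that exponent. There, by \eqref{s3}, eliminating a Reynolds stress of size $m$ costs dissipation at the rate $m^{r/2}$, whereas the mixing of Sect.~\ref{mix} gains energy at a rate linear in $m$. The first quantity dominates for small $m$. Whether every datum admits a solution with $E(t)\le E_0$ when $r=r_*$ remains open.

\end{document}
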